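\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\def\R{{\mathbb{R}}}
\def\phi{\varphi}
\def\e{\varepsilon}
\def\cO{\mathcal{O}}

\begin{document}

\title[On Monge's transport problem]{Partial regularity in Monge's mass transport problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Monge's problem in $\R^n$, with cost $|x-y|$, for two H\"older densities with disjoint supports. Assuming that no line meets the supports alternately four times, we prove that the monotone optimal map is a locally bi-H\"older homeomorphism between open sets of full measure. On an open set that carries the whole transport, the potential is $C^{2,\alpha}$ and the transport density is $C^\alpha$. An example with smooth densities shows that the assumption on the supports cannot be dropped.
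\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge 2$ and $0<\alpha<1$, and let $f,g$ be nonnegative functions on $\R^n$ with the same positive integral. We suppose that $f$ is $\alpha$-H\"older continuous on a convex body $C^+$ and vanishes outside it, and that the same holds for $g$ and a convex body $C^-$. This covers uniform densities on convex bodies, as well as all compactly supported H\"older densities, whatever the shape of their supports. We set
$$
\Omega^+=\{f>0\}\cap\operatorname{int}C^+,\quad \Omega^-=\{g>0\}\cap\operatorname{int}C^-,\quad X=\overline{\Omega^+},\quad Y=\overline{\Omega^-},
$$
and we always assume that $X\cap Y=\varnothing$.

Monge's problem is to minimize $\int|x-T(x)|f(x)\,dx$ among the maps $T$ that push $f\,dx$ forward to $g\,dx$. Fix a {\em Kantorovich potential}, that is, a $1$-Lipschitz function $u$ maximizing $\int u(f-g)$. A {\em ray} is a maximal segment along which $u$ has slope one. There is an optimal map $T$, unique up to null sets, which preserves the order of points on each ray (see \cite{EG,CFM,TW,FM} and \cite[Chapter~3]{San}). It is called the {\em monotone optimal map}. The {\em transport density} is the function $\sigma\in L^1(\R^n)$ defined by
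$$
\int\phi\,\sigma\,dx=\int\Big(\int_{[x,T(x)]}\phi\,d\mathcal H^1\Big)f(x)\,dx\qquad(\phi\in C_c(\R^n)).
$$
Together with $u$, it solves the Monge--Kantorovich system
$$
-\operatorname{div}(\sigma\nabla u)=f-g,\qquad |\nabla u|=1\ \text{ a.e. on }\{\sigma>0\}.
$$

We ask whether $u$, $\sigma$ and $T$ are regular outside a closed negligible set. The answer depends on the relative position of the supports.

\begin{definition}
The sets $X$ and $Y$ are {\em interlaced} if some straight line contains four points that belong, in this order, to $X$, $Y$, $X$, $Y$.
\end{definition}

For instance, $X$ and $Y$ are not interlaced if a hyperplane separates them or, more generally, if one of them does not meet the convex hull of the other.

\begin{theorem}\label{t:pot}
If $X$ and $Y$ are not interlaced, there is an open set $\cO$, outside which $f$, $g$ and $\sigma$ vanish almost everywhere, such that $u\in C^{2,\alpha}_{loc}(\cO)$, $\sigma\in C^{\alpha}_{loc}(\cO)$, and $\sigma>0$ on $\cO$.
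\end{theorem}

\begin{theorem}\label{t:map}
If $X$ and $Y$ are not interlaced, there are relatively closed sets $\Sigma^\pm\subset\Omega^\pm$ of Lebesgue measure zero such that $T$ is a homeomorphism from $\Omega^+\setminus\Sigma^+$ onto $\Omega^-\setminus\Sigma^-$. Both $T$ and $T^{-1}$ are locally $\alpha$-H\"older continuous on these sets.
\end{theorem}

Here $\sigma$ and $T$ stand for suitable representatives. Disjointness of the supports alone is not enough.

\begin{theorem}\label{t:ex}
For every $n\ge2$ there are $f,g\in C^\infty_c(\R^n)$, with disjoint supports, such that $T$ has no continuous representative on any open subset of $\Omega^+$ of full measure.
\end{theorem}

For the quadratic cost, regularity outside a closed null set is due to Figalli and Kim \cite{FK}. De Philippis and Figalli \cite{DF} extended it to twisted costs with invertible mixed Hessian. Monge's original cost has neither property, and its regularity theory has remained largely open. Away from their ends, the direction of the rays is Lipschitz \cite{EG,CFM}, but $T$ and $\sigma$ depend on the derivative of this direction and on the position of the ends. The closest earlier result is that of Fragal\`a, Gelli and Pratelli \cite{FGP}. They proved continuity of $T$ and $\sigma$ inside the transport set when $n=2$ and the densities are continuous and positive on disjoint convex supports. In the negative direction, Li, Santambrogio and Wang \cite{LSW} showed that $T$ need not be Lipschitz for smooth data; see also \cite{CI}. To our knowledge, Theorems~\ref{t:pot} and \ref{t:map} are the first general continuity results for $\sigma$ and $T$ in dimension $n\geq3$, even for uniform densities on two disjoint convex bodies. We do not treat overlapping supports, nor do we claim regularity along every ray.

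Our strategy comes from the work of Albano, Cannarsa and Scarinci \cite{ACS} on subelliptic eikonal equations. They show that second order information at a single point rules out conjugate points on the characteristic through it, and hence gives smoothness on a neighbourhood. Such information is available almost everywhere, so the singular support is negligible. Their characteristics start from a prescribed smooth hypersurface. Here there is no such hypersurface, and its role is taken by the balance of mass along the rays. This is a nonlocal elliptic equation in $n-1$ variables, akin to the one derived by McCann and Pass \cite{MP} for transport between unequal dimensions. We study it by an improvement of flatness modelled on those of Caffarelli \cite{C} and Savin \cite{Sav}. The main difficulty is that the ends of a ray depend on the solution at all scales, and may be conjugate points.

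\section{Proofs}

Let $\gamma$ be the image of $f\,dx$ under $x\mapsto(x,T(x))$, and let
$$
\Gamma=\{(x,y)\in X\times Y~:~u(x)-u(y)=|x-y|\}.
$$
We use the following standard facts (see \cite[Chapter~3]{San}).
\begin{enumerate}
\item[(R1)] The measure $\gamma$ is concentrated on the compact set $\Gamma$. In particular, $\Gamma$ projects onto $X$ and onto $Y$.
\item[(R2)] If $(x,y)\in\Gamma$, then $u$ is differentiable on the open segment $]x,y[$, and $\nabla u=(x-y)/|x-y|$ at every point of $[x,y]$ where $u$ is differentiable.
\end{enumerate}
We also need Ilmanen's insertion lemma (see \cite{B,FZ}).
\begin{enumerate}
\item[(R3)] If $v_-\le v_+$ on $\R^m$, and $v_-+C|z|^2$ and $C|z|^2-v_+$ are convex for some $C$, then there is $v\in C^{1,1}_{loc}(\R^m)$ with $v_-\le v\le v_+$.
\end{enumerate}
Until the proof of Theorem~\ref{t:ex}, $X$ and $Y$ are not interlaced.

\medskip\noindent
\emph{Coordinates near a ray.}
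Fix $(x_0,y_0)\in\Gamma\cap(\Omega^+\times\Omega^-)$. On the ray through these points, let $x^*$ be the point of $X$ where $u$ is largest and $y^*$ the point of $Y$ where $u$ is smallest. Since the supports are not interlaced, on the way from $x^*$ to $y^*$ all the points of $X$ come before all the points of $Y$. Put the origin between the two groups, and let the ray lie on the last coordinate axis, with $u$ increasing upwards.

Set $m=n-1$. We write points as $(z,s)\in\R^m\times\R$, call $s$ the height, and identify $z$ with $(z,0)$. We can choose $a,L,L'>0$ such that $x^*_n<L$, $y^*_n>-L'$, and the axis has the following property:
\begin{equation}\label{eq:miss}
\begin{gathered}
\text{it does not meet $Y$ at heights in $[-a,L]$,}\\
\text{nor $X$ at heights in $[-L',a]$.}
\end{gathered}
\end{equation}
Put $I^+=[a,L]$ and $I^-=[-L',-a]$. The functions
\begin{align*}
v_-(z)&=\max\{u(x)-|x-z|~:~x\in X,\ x_n\ge a\},\\
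v_+(z)&=\min\{u(y)+|y-z|~:~y\in Y,\ y_n\le -a\}
\end{align*}
satisfy $v_-\le u\le v_+$ on $\R^m$, and (R3) applies to them. Let $v$ be the inserted function.

If $(x,y)\in\Gamma$, $x_n\ge a$, $y_n\le-a$, and $[x,y]$ crosses $\R^m$ at $z$, then
\begin{equation}\label{eq:cross}
v(z)=u(x)-|x-z|=u(y)+|y-z|.
\end{equation}
Thus $z$ minimizes $v+|x-\cdot|$ and maximizes $v-|y-\cdot|$. In particular, $\nabla v(0)=0$.

Let $D\subset\R^m$ be an open ball about $0$, of radius at most $1$, on which $|\nabla v|\le1/2$. For $z\in D$ and $p=\nabla v(z)$, define
$$
\xi(z)=\Big(\frac{p}{\sqrt{1-|p|^2}},1\Big),\qquad \Psi(z,s)=z+s\,\xi(z),
$$
$$
N(z)=\sqrt{1-|p|^2}\,(I-p\otimes p).
$$
The Jacobian determinant of $\Psi$ is $\det(N+s\nabla^2v)/\det N$ wherever $\nabla v$ is differentiable.

We shrink $D$ so that \eqref{eq:miss} holds for all the lines $\Psi(z,\cdot)$, $z\in\overline D$, and so that
\begin{equation}\label{eq:heights}
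(x,y)\in\Gamma,\ \ [x,y]\cap D\ne\varnothing\quad\Longrightarrow\quad a<x_n<L,\ \ -L'<y_n<-a.
\end{equation}
The latter is possible because $\Gamma$ is compact and, by (R2), a pair in $\Gamma$ whose segment contains the origin lies on $[x^*,y^*]$.

\medskip\noindent
\emph{The ends of the rays.}
Let $W=\diam(X\cup Y)+1$. For a function $R$ on $\{w\in\R^m:|w|\le W\}$, put $\|R\|=\sup_{w\ne0}|R(w)|/|w|^2$. We apply this to the Taylor remainders
$$
R_\phi(z)(w)=\phi(z+w)-\phi(z)-\langle\nabla\phi(z),w\rangle
$$
and, for $s\in I^+\cup I^-$, to
$$
k(z,s)(w)=\sgn(s)\big(|s\xi(z)|-|s\xi(z)-w|\big)-\langle\nabla v(z),w\rangle.
$$
For $s\in I^+$, the inequality $R_v(z)\ge k(z,s)$ says that $z$ minimizes $v+|\Psi(z,s)-\cdot|$ on $\overline B_W(z)$. For $s\in I^-$, the reverse inequality says that $z$ maximizes $v-|\Psi(z,s)-\cdot|$ there.

By Taylor's formula, $(z,s)\mapsto k(z,s)$ is Lipschitz for the norm $\|\cdot\|$, and
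\begin{equation}\label{eq:k2}
k(z,s)(w)=-\frac1{2s}\langle N(z)w,w\rangle+O(|w|^3).
\end{equation}
Moreover, $\partial_sk=|\xi|(1-\sgn(s)\cos\vartheta)\ge\frac12\sin^2\vartheta$, where $\vartheta$ is the angle between $\xi$ and $s\xi-w$. Since $w$ is horizontal, this gives
\begin{equation}\label{eq:k3}
\partial_sk(z,s)(w)\ge c|w|^2
\end{equation}
for some $c>0$. Define
\begin{align*}
b^+(z,R)&=\max\big(\{a\}\cup\{s\in I^+:R\ge k(z,s)\}\big),\\
b^-(z,R)&=\min\big(\{-a\}\cup\{s\in I^-:R\le k(z,s)\}\big),
\end{align*}
and write $b^\pm(z)=b^\pm(z,R_v(z))$. By \eqref{eq:k3}, an error $\lambda|w|^2$ is absorbed by a change of $\lambda/c$ in $s$. Hence, for both signs and all $\lambda\geq0$,
\begin{equation}\label{eq:b}
R'\ge R-\lambda|w|^2\quad\Longrightarrow\quad b^\pm(z',R')\ge b^\pm(z,R)-C(\lambda+|z-z'|).
\end{equation}

\medskip\noindent
\emph{The balance of mass.}
Some of the mass near our ray may be transported without crossing $\R^m$, and we discard it as follows. Writing $\Psi=\Psi(z,s)$, put
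$$
\Phi(z,s)=\begin{cases}
\displaystyle v(z)+|\Psi-z|-\min_{y\in Y,\ y_n\ge-a}\big(u(y)+|\Psi-y|\big),&s\in I^+,\\[3mm]
\displaystyle \max_{x\in X,\ x_n\le a}\big(u(x)-|\Psi-x|\big)-v(z)+|\Psi-z|,&s\in I^-,
\end{cases}
$$
with $\Phi=-\infty$ if the relevant set is empty. Let $h(z,s)=f(\Psi)$ if $s\in I^+$ and $\Phi\le0$, let $h(z,s)=-g(\Psi)$ if $s\in I^-$ and $\Phi\le0$, and let $h=0$ otherwise. Then $h$ is bounded, $s\,h(z,s)\ge0$ and, after shrinking $D$ once more,
\begin{equation}\label{eq:h}
\int|h(z,s)-h(z',s)|\,ds\le C|z-z'|^\alpha\qquad(z,z'\in D).
\end{equation}

We check \eqref{eq:h} on $I^+$; the other half is symmetric. By \eqref{eq:miss}, no $y\in Y$ with $y_n\ge-a$ lies on the closed half-line from $\Psi(z,s)$ through $z$. By compactness, $\partial_s(|\Psi-z|-|\Psi-y|)\ge c>0$ for all such $y$. So $\Phi$ is Lipschitz and increases in $s$ at rate at least $c$, and the ends of the interval $\{\Phi(z,\cdot)\le0\}$ are Lipschitz in $z$.

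Next, let $s_0$ be the height of $x_0$. If $D$ is small, a ball of fixed radius about $\Psi(z,s_0)$ lies in $C^+$. By convexity, if $\Psi(z,s)\in C^+$, then $\Psi(z',(1-\lambda)s+\lambda s_0)\in C^+$ for $\lambda=\min(1,C|z-z'|)$. So the ends of the interval $\{\Psi(z,\cdot)\in C^+\}$ are Lipschitz in $z$ as well. Now \eqref{eq:h} follows from $f\in C^\alpha(C^+)$.

For a symmetric matrix, let $\det_+$ denote the product of the positive parts of its eigenvalues. For symmetric $A$ and $b=(b^-,b^+)$ with $b^-<0<b^+$, set
$$
J(z,A,s)=\frac{\det_+(N(z)+sA)}{\det N(z)},\qquad F(z,A,b)=\int_{b^-}^{b^+}h(z,s)J(z,A,s)\,ds.
$$
The function $J$ is locally Lipschitz. Since $sh\ge0$,
\begin{equation}\label{eq:mono}
F\text{ is nondecreasing in each of }A,\ b^-,\ b^+.
\end{equation}
Where $\nabla v$ is differentiable, we write $J(z,s)=J(z,\nabla^2v(z),s)$ and
$$
M^+(z)=\int_a^{b^+(z)}|h|J\,ds,\qquad M^-(z)=\int_{b^-(z)}^{-a}|h|J\,ds.
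$$
Let $\gamma_D$ be the restriction of $\gamma$ to the pairs whose segment meets $D$, and let $z(x,y)$ be the crossing point.

\begin{lemma}\label{l:mass}
If $b^-(z)\le s\le b^+(z)$, $|s|>a$ and $h(z,s)\ne0$, then
\begin{equation}\label{eq:u}
u(\Psi(z,s))=v(z)+s|\xi(z)|.
\end{equation}
The images of $\gamma_D$ under $(x,y)\mapsto(z(x,y),x_n)$ and $(x,y)\mapsto(z(x,y),y_n)$ are the restrictions of $|h|J\,dz\,ds$ to $\{a<s<b^+(z)\}$ and to $\{b^-(z)<s<-a\}$, respectively. In particular $M^+=M^-$ almost everywhere, that is,
\begin{equation}\label{eq:main}
F\big(z,\nabla^2v(z),b(z)\big)=0\qquad\text{for a.e. }z\in D.
\end{equation}
\end{lemma}

\noindent\emph{Proof.}
By symmetry, we only consider positive heights. Call $(z,s)$ admissible if $z\in D$, $a<s\le b^+(z)$ and $\Phi(z,s)\le0$. If $(x,y)\in\Gamma$ and $[x,y]$ meets $D$ at $z$, then \eqref{eq:heights} and \eqref{eq:cross} show that $x=\Psi(z,x_n)$ and that $(z,x_n)$ is admissible.

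Conversely, let $(z,s)$ be admissible with $x=\Psi(z,s)\in X$, and let $(x,y)\in\Gamma$. We claim that $v(z)+|x-z|\le u(x)$. If $y_n\ge-a$, this follows from $\Phi\le0$. Otherwise $[x,y]$ crosses $\R^m$ at some $z'\in\overline B_W(z)$, and
$$
v(z)+|x-z|\le v(z')+|x-z'|=u(x).
$$
On the other hand, $u\le v(z)+|\cdot-z|$ on $X\cap\{x_n\ge a\}$, because $v\ge v_-$. So equality holds at $x$, which proves \eqref{eq:u}.

If, in addition, $x\in\Omega^+$ and $u$ is differentiable at $x$, it follows that $\nabla u(x)=(x-z)/|x-z|$. Thus $z$ is determined by $x$, and $z\in[x,y]$ by (R2) and \eqref{eq:miss}. Therefore almost every $x\in\Omega^+$ has exactly one admissible preimage under $\Psi$ if $[x,T(x)]$ meets $D$, and none otherwise. By \eqref{eq:k2}, $N+s\nabla^2v\ge0$ at almost every admissible point, so the Jacobian of $\Psi$ equals $J$ there. The area formula now gives the image of $\gamma_D$. \hfill$\square$

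\medskip
The next lemma plays the role of \cite[Lemma~1]{ACS}.

\begin{lemma}\label{l:reg}
Suppose that, at a point $z_0\in D$,
\begin{description}
\item[a)] $\nabla v$ is differentiable,
\item[b)] $M^+(z_0)>0$ and $M^-(z_0)>0$.
\end{description}
Then $v$ is of class $C^{2,\alpha}$ near $z_0$.
\end{lemma}

We prepare its proof. Put $A_0=\nabla^2v(z_0)$, $R_0=R_v(z_0)$ and $b_0^\pm=b^\pm(z_0)$. By b), $|b_0^\pm|>a$, so \eqref{eq:k2} gives $N(z_0)+b_0^\pm A_0\ge0$. Since $N(z_0)>0$, the matrix $N(z_0)+sA_0$ is positive definite for $b_0^-<s<b_0^+$. In other words, there are no conjugate points between the two ends. Hence, by b) and $sh\geq0$,
$$
G=\int_{b_0^-}^{b_0^+}s\,h(z_0,s)\,J(z_0,s)\,\big(N(z_0)+sA_0\big)^{-1}ds
$$
is positive definite. Its integrand is bounded, by Cramer's rule. Dominated convergence and \eqref{eq:h} show that
\begin{equation}\label{eq:lin}
F(z,A+B,b)=F(z,A,b)+\tr(GB)+o(|B|)
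\end{equation}
as $(z,A,b,B)\to(z_0,A_0,b_0,0)$.

We measure flatness by
$$
E(z,r)=r^{-2}\min_P\|v-P\|_{L^\infty(B_r(z))},
$$
where $P$ ranges over the polynomials of degree at most two. Fix a kernel in $C_c^\infty(B_1)$ with integral one and vanishing first and second moments. Let $v_r$ be the convolution of $v$ with this kernel at scale $r$. The convolution reproduces each $P$. So, if $E(z,r)\le\e$, then at the point $z$
\begin{equation}\label{eq:moll}
|v-v_r|\le C\e r^2,\qquad|\nabla^3v_r|\le C\e/r,\qquad|\nabla^2v_{\theta r}-\nabla^2v_r|\le C\theta^{-2}\e
\end{equation}
for $0<\theta<1$. On bounded sets, $\nabla v$ is Lipschitz and $|\nabla v_r-\nabla v|\le Cr$. Hence, with no flatness assumption,
\begin{equation}\label{eq:far}
|R_v(z)(w)-R_{v_r}(z')(w)|\le C(r+|z-z'|)\,|w|\qquad(z,z'\in D).
\end{equation}

\begin{lemma}\label{l:flat}
Under the assumptions of Lemma~\ref{l:reg}, there are $\theta\in\,]0,1/2[$ and $\delta>0$ with the following property. If $r,\e>0$,
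$$
|\bar z-z_0|\le\delta,\qquad\e\le\delta,\qquad r^\alpha\le\delta\e,\qquad\|R_{v_r}(\bar z)-R_0\|\le\delta,
$$
and $E(z,r)\le\e$ whenever $|z-\bar z|\le2r/\e$, then $E(\bar z,\theta r)\le\theta^\alpha\e$.
\end{lemma}

\noindent\emph{Proof.}
Let $(z_j,r_j,\e_j)$ satisfy the hypotheses with $\delta=1/j$. We show that, along a subsequence,
\begin{equation}\label{eq:goal}
\limsup_j\ \e_j^{-1}E(z_j,\theta r_j)\le C_0\theta\qquad(0<\theta<1/2),
\end{equation}
with $C_0$ independent of the sequence. Once $\theta$ is fixed with $C_0\theta<\theta^\alpha$, the lemma follows by contradiction.

We drop the index from $r_j$ and $\e_j$, and note that $r\le r^\alpha=o(\e)$. Put
$$
R_j=R_{v_r}(z_j),\qquad A_j=\nabla^2v_r(z_j),\qquad b_j^\pm=b^\pm(z_j,R_j),
$$
and $c_j=F(z_j,A_j,b_j)/\e$. Since $\|R_j-R_0\|\to0$, we have $A_j\to A_0$ and, by \eqref{eq:b}, $b_j\to b_0$. Let $P_j$ be the second order Taylor polynomial of $v_r$ at $z_j$, and let
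$$
\omega_j(\zeta)=\frac{(v-P_j)(z_j+r\zeta)}{\e r^2}\qquad(|\zeta|\le2).
$$
Each $\omega_j$ is $C^{1,1}$. By \eqref{eq:moll}, $|\omega_j|$ is bounded by a constant depending only on $m$ and the kernel.

Call $\zeta\in B_1$ a {\em lower $\Lambda$-point} of $\omega_j$ if
$$
\omega_j(\zeta+w)\ge\omega_j(\zeta)+\langle\nabla\omega_j(\zeta),w\rangle-\Lambda|w|^2\qquad(|w|\le1),
$$
and an {\em upper $\Lambda$-point} if it is a lower $\Lambda$-point of $-\omega_j$. At such points $|\nabla\omega_j|\le C+\Lambda$.

\smallskip
{\em Step 1: the ends of the ray at a lower point.}
Fix $\Lambda$; in this step, constants may depend on it. Let $\zeta$ be a lower $\Lambda$-point and $z=z_j+r\zeta$. We claim that
\begin{equation}\label{eq:R}
R_v(z)\ge R_j-C\e|w|^2.
\end{equation}
For $|w|\ge r/\e$, this follows from \eqref{eq:far}. For $|w|\le r$, we have
$$
R_v(z)(w)\ge\tfrac12\langle A_jw,w\rangle-\Lambda\e|w|^2,\qquad R_j(w)\le\tfrac12\langle A_jw,w\rangle+C\e|w|^2.
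$$
For $r\le|w|\le r/\e$, all the points involved lie in $\overline B_{2r/\e}(z_j)$, where \eqref{eq:moll} holds. The bound on $\nabla\omega_j(\zeta)$ gives $|\nabla v(z)-\nabla v_r(z)|\le C\e r$. Therefore
\begin{align*}
|R_v(z)(w)-R_{v_r}(z)(w)|&\le C\e(r^2+r|w|),\\
|R_{v_r}(z)(w)-R_j(w)|&\le C(\e/r)\,|z-z_j|\,|w|^2.
\end{align*}
This proves \eqref{eq:R}. By \eqref{eq:b},
\begin{equation}\label{eq:ends1}
b^\pm(z)\ge b_j^\pm-C\e.
\end{equation}

Call the end $b_0^\pm$ {\em conjugate} if $N(z_0)+b_0^\pm A_0$ is singular. At an end that is not conjugate we claim that, for large $j$,
\begin{equation}\label{eq:ends2}
b^\pm(z)\ge b_j^\pm-C'r.
\end{equation}

Suppose that $b_0^+$ is not conjugate. By \eqref{eq:k2}, there are $\rho,c>0$ such that $R_0\ge k(z_0,b_0^+)+c|w|^2$ for $|w|\le\rho$. By \eqref{eq:R}, $R_v(z)\ge k(z,b_j^+)$ for $|w|\le\rho$ and large $j$. For $|w|\ge\rho$, \eqref{eq:far} and \eqref{eq:k3} give
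$$
R_v(z)\ge R_j-Cr|w|^2\ge k(z_j,b_j^+)-Cr|w|^2\ge k(z,b_j^+-C'r).
$$
So \eqref{eq:ends2} holds for $b^+$.

Suppose that $b_0^-$ is not conjugate, so that $R_0\le k(z_0,b_0^-)-c|w|^2$ for $|w|\le\rho$. Assume that $s:=b^-(z)+C'r<b_j^-$. By \eqref{eq:ends1}, $s=b_0^-+o(1)$. Hence $R_j\le k(z_j,s)$ for $|w|\le\rho$ and large $j$. For $|w|\ge\rho$ and $C'$ large,
$$
R_j\le R_v(z)+Cr|w|^2\le k(z,b^-(z))+Cr|w|^2\le k(z_j,s).
$$
Thus $b_j^-\le s$, a contradiction. This proves \eqref{eq:ends2}.

\smallskip
{\em Step 2: the linearized inequality.}
Let $z$ be as in Step~1, and assume that \eqref{eq:main} holds at $z$. Let $\tilde b^\pm$ be the right-hand side of \eqref{eq:ends1} at a conjugate end, and that of \eqref{eq:ends2} otherwise. Let $B$ be a symmetric matrix in a fixed bounded set, with $B\le\nabla^2\omega_j(\zeta)$. By \eqref{eq:mono} and \eqref{eq:h},
$$
0\ge F(z,A_j+\e B,\tilde b)=F(z_j,A_j+\e B,\tilde b)+O(r^\alpha).
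$$
Replacing $\tilde b$ by $b_j$ changes the right-hand side by $o(\e)$. Indeed, a conjugate end moves by $O(\e)$, over an interval on which $J(z_j,A_j+\e B,\cdot)=o(1)$, and any other end moves by $O(r)$. So \eqref{eq:lin} yields
\begin{equation}\label{eq:key}
c_j+\tr(GB)\le o(1),
\end{equation}
uniformly in $\zeta$ and $B$. The setting is invariant under $(v,s,h)\mapsto(-v,-s,-h)$. Hence $c_j+\tr(GB)\ge-o(1)$ at almost every upper $\Lambda$-point, for bounded $B\ge\nabla^2\omega_j(\zeta)$.

Given $\tau\in\,]0,1[$ and $\Lambda>0$, let $Z_j$ be the compact set of minimum points on $\overline B_2$ of the functions
$$
\omega_j(\zeta)+\tfrac\Lambda2\langle G^{-1}(\zeta-e),\zeta-e\rangle,\qquad|e|\le1-\tau.
$$
If $\Lambda\ge C\tau^{-2}$, then $Z_j\subset B_1$, and $Z_j$ consists of lower $C\Lambda$-points. The Lipschitz map
\begin{equation}\label{eq:vertex}
\zeta\mapsto\zeta+\Lambda^{-1}G\nabla\omega_j(\zeta)
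\end{equation}
sends $Z_j$ onto $\overline B_{1-\tau}$, so $Z_j$ has positive measure. Taking $\tau=1/2$ and $B=-\Lambda G^{-1}$ in \eqref{eq:key}, we see that $c_j\le C$ for large $j$. Likewise $c_j\ge-C$, and we may assume that $c_j\to c_\infty$.

Now let $\Lambda$ be arbitrary. At almost every lower $\Lambda$-point we have $S:=\nabla^2\omega_j+2\Lambda I\ge0$. If $|S|>\Lambda'$, we may use $B=-2\Lambda I+\Lambda'S/|S|$ in \eqref{eq:key}. Since $G>0$, this is impossible for a suitable fixed $\Lambda'$ and large $j$. So $\nabla^2\omega_j$ is bounded at these points, and we may take $B=\nabla^2\omega_j$. We conclude that, for each fixed $\Lambda$,
\begin{equation}\label{eq:key2}
c_\infty+\tr(G\nabla^2\omega_j)\le o(1)\qquad\text{at a.e. lower $\Lambda$-point.}
\end{equation}
The reverse inequality holds at almost every upper $\Lambda$-point.

\smallskip
{\em Step 3: compactness.}
Along a subsequence, the graphs of $\omega_j$ over $\overline B_2$ converge in the Hausdorff distance. Let $\omega_*(\zeta)\le\omega^*(\zeta)$ be the least and the greatest height of the limit set over $\zeta$. Then $\omega_*$ is lower semicontinuous and $\omega^*$ is upper semicontinuous.

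Let $\phi\in C^2$, and suppose that $\omega_*-\phi$ has a strict minimum over $\overline B_2$ at $\zeta_0\in B_1$. For $j$ large and $e$ in a small ball about $0$, the minimum points of $\omega_j-\phi-\langle e,\cdot\rangle$ are as close to $\zeta_0$ as we wish. They are lower $\Lambda$-points, with $\Lambda$ depending only on $\phi$. They form a set of positive measure, because the Lipschitz map $\nabla(\omega_j-\phi)$ sends them onto a ball. At almost all of them $\nabla^2\omega_j\ge\nabla^2\phi$. So \eqref{eq:key2} gives $c_\infty+\tr(G\nabla^2\phi(\zeta_0))\le0$. Since $\omega_*$ is bounded, such test functions suffice to show that it is a viscosity supersolution of
\begin{equation}\label{eq:limit}
c_\infty+\tr(G\nabla^2\omega)=0\qquad\text{in }B_1.
\end{equation}
Likewise, $\omega^*$ is a subsolution.

Next we show that $\omega_*=\omega^*$ almost everywhere in $B_1$. At almost every point of $Z_j$, the differential of \eqref{eq:vertex} has nonnegative eigenvalues. By \eqref{eq:key2}, its trace is at most $m+C/\Lambda$ for large $j$. The area formula and the inequality of arithmetic and geometric means give
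$$
|Z_j|\ge(1+C/\Lambda)^{-m}\,|B_{1-\tau}|.
$$
The same bound holds for the corresponding set of upper points. Hence, given $\lambda>0$, there is $\Lambda$ such that, for large $j$, the points that are both lower and upper $\Lambda$-points fill $B_1$ up to measure $\lambda$. So do the points $\zeta$ that have this property for infinitely many $j$. For such $\zeta$ and $j$,
$$
|\omega_j(\zeta+w)-\omega_j(\zeta)|\le(C+2\Lambda)|w|\qquad(|w|\le1),
$$
and therefore $\omega_*(\zeta)=\omega^*(\zeta)$. As $\lambda$ is arbitrary, the assertion follows.

After a linear change of variables and the subtraction of a quadratic polynomial, $\omega_*$ is superharmonic and $\omega^*$ is subharmonic. Since they agree almost everywhere, both coincide with one smooth solution $\omega$ of \eqref{eq:limit}. Thus $\omega_j\to\omega$ locally uniformly in $B_1$. Interior estimates bound $\nabla^3\omega$ on $B_{1/2}$ in terms of $m$, $G$ and the kernel. This gives \eqref{eq:goal}. \hfill$\square$

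\medskip\noindent
\emph{Proof of Lemma~\ref{l:reg}.}
Let $\theta,\delta$ be given by Lemma~\ref{l:flat}. For $\e\le\delta$ and $r$ to be chosen, put
$$
r_i=\theta^ir,\qquad\e_i=\theta^{i\alpha}\e,\qquad\rho_i=r+2\sum_{l\ge i}r_l/\e_l,\qquad D_i=\overline B_{\rho_i}(z_0).
$$
The series converges because $\alpha<1$, and $\rho_0=\Lambda r$ with $\Lambda$ independent of $r$. We prove by induction that, for all $z\in D_i$,
\begin{equation}\label{eq:ind}
E(z,r_i)\le\e_i,\qquad\|R_{v_{r_i}}(z)-R_0\|\le\frac\delta2+C_1\sum_{l<i}\e_l,
\end{equation}
where $C_1$ does not depend on $\e$, $r$ or $i$. We first fix $\e$ so that $C_1\sum_l\e_l\le\delta/2$. We then take $r$ so small that $r^\alpha\le\delta\e$, $\rho_0\le\delta$, $D_0\subset D$, and \eqref{eq:ind} holds for $i=0$.

To see that the last requirement can be met, let $r\to0$. By a), $E(\cdot,r)\to0$ and $\nabla^2v_r\to A_0$ uniformly on $\overline B_{(\Lambda+\Lambda')r}(z_0)$, for each fixed $\Lambda'$. So, for $z\in D_0$, the quotient $|R_{v_r}(z)(w)-R_0(w)|/|w|^2$ tends to zero uniformly for $|w|\le\Lambda'r$. For larger $w$ it is at most $C(1+\Lambda)/\Lambda'$, by \eqref{eq:far}. It suffices to take $\Lambda'$ large.

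Assume \eqref{eq:ind}, and let $z\in D_{i+1}$. Then $\overline B_{2r_i/\e_i}(z)\subset D_i$, so Lemma~\ref{l:flat} gives $E(z,r_{i+1})\le\e_{i+1}$. Moreover,
$$
|R_{v_{r_{i+1}}}(z)(w)-R_{v_{r_i}}(z)(w)|\le C_1\e_i|w|^2.
$$
This follows from the last bound in \eqref{eq:moll} if $|w|\le r_i/\e_i$, and from \eqref{eq:far} otherwise. The induction is complete.

Therefore $E(z,t)\le Ct^\alpha$ for all $z\in B_r(z_0)$ and $t\le r$. By Campanato's characterization of H\"older spaces, $v$ is $C^{2,\alpha}$ near $z_0$. \hfill$\square$

\medskip\noindent
\emph{Proof of Theorem~\ref{t:pot}.}
Let $D_*$ be the set of points of $D$ that satisfy a) and b). By Rademacher's theorem and Lemma~\ref{l:mass}, $z(x,y)\in D_*$ for $\gamma_D$-almost every $(x,y)$.

Near a point of $D_*$ we have $\|R_v(z)-R_v(z')\|\le C|z-z'|^\alpha$. This follows from Lemma~\ref{l:reg} for small $w$, and from the Lipschitz continuity of $\nabla v$ for the remaining $w$. By \eqref{eq:b} and \eqref{eq:h}, $b^\pm$ and $M^\pm$ are $C^\alpha$ there. Hence $D_*$ is open, and $M^+=M^-=:M$ everywhere on it.

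Define the flux
$$
\mu(z,s)=\int_s^{b^+(z)}h(z,t)J(z,t)\,dt,
$$
which is locally $C^\alpha$ for $z\in D_*$, and the open set
$$
O=\{(z,s)~:~z\in D_*,\ b^-(z)<s<b^+(z),\ \mu(z,s)>0\}.
$$
Let $(z,s)\in O$. Between the two ends, $h(z,\cdot)$ is positive at some height above $\max(s,a)$ and negative at some height below $\min(s,-a)$. By \eqref{eq:u}, $\Psi(z,s)$ is then interior to the segment of a pair in $\Gamma$, and
\begin{equation}\label{eq:grad}
\nabla u(\Psi(z,s))=\xi(z)/|\xi(z)|.
\end{equation}
So $\Psi(z,s)$ determines $z$, and $\Psi$ is injective on $O$. It is locally $C^{1,\alpha}$, with Jacobian $J>0$. Hence $\Psi(O)$ is open, and \eqref{eq:grad} shows that $u\in C^{2,\alpha}_{loc}(\Psi(O))$.

If the segment of a pair in $\Gamma$ passes through $\Psi(z,s)$, with $(z,s)\in O$, then it contains $z$, by (R2), \eqref{eq:grad} and \eqref{eq:miss}. So only $\gamma_D$ contributes to $\sigma$ on $\Psi(O)$. Lemma~\ref{l:mass} gives
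$$
\int\phi\,\sigma\,dx=\int_O(\phi\circ\Psi)\,|\xi|\,\mu\,dz\,ds\qquad\big(\phi\in C_c(\Psi(O))\big).
$$
Thus $\sigma\circ\Psi=|\xi|\mu/J$, which is positive and locally $C^\alpha$ on $O$. By Lemma~\ref{l:mass} again, $[x,y]\subset\Psi(O)$ for $\gamma_D$-almost every $(x,y)$.

Finally, the segments of all pairs close to $(x_0,y_0)$ meet $D$. Countably many such neighbourhoods cover $\Gamma\cap(\Omega^+\times\Omega^-)$, which has full $\gamma$-measure. Let $\cO$ be the union of the corresponding sets $\Psi(O)$. Then $[x,y]\subset\cO$ for $\gamma$-almost every $(x,y)$, so $f$, $g$ and $\sigma$ vanish almost everywhere outside $\cO$. \hfill$\square$

\medskip\noindent
\emph{Proof of Theorem~\ref{t:map}.}
With $O$ and $\mu$ as above, consider the open sets
$$
O^\pm=\{(z,s)\in O~:~\pm s>a,\ \Psi(z,s)\in\Omega^\pm,\ \Phi(z,s)<0\}.
$$
The two measures in Lemma~\ref{l:mass} are concentrated on $O^+$ and $O^-$. Disintegrate $\gamma_D$ with respect to $z(x,y)$. Since $T$ preserves order on rays, the source mass above $x$ equals the target mass above $y$. That is, for $\gamma_D$-almost every pair $x=\Psi(z,s)$, $y=\Psi(z,t)$,
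\begin{equation}\label{eq:T}
(z,s)\in O^+,\qquad(z,t)\in O^-,\qquad\mu(z,s)+\mu(z,t)=M(z).
\end{equation}

The function $\mu(z,\cdot)$ is monotone on each side of $0$. On $O^\pm$ its derivative $-hJ$ is continuous and does not vanish. Hence, for given $z$, each of $s,t$ determines the other in \eqref{eq:T}. The sets of $(z,s)$ and of $(z,t)$ for which a solution exists are open, and the dependence is locally $C^\alpha$ in both directions, because $\mu$ and $M$ are. So \eqref{eq:T} defines a locally bi-H\"older homeomorphism, of exponent $\alpha$, between open subsets of $\Omega^+$ and $\Omega^-$. Its graph contains $\gamma$-almost every pair $(x,y)$ with $x$ in its domain or $y$ in its range.

Two homeomorphisms obtained from different balls $D$ agree almost everywhere on their common domain, hence everywhere on it. The same holds for their inverses. Together they define a homeomorphism between open subsets of $\Omega^+$ and $\Omega^-$ that carry all the mass of $f$ and $g$. Let $\Sigma^\pm$ be the complements of these sets in $\Omega^\pm$. They are Lebesgue null, since $f>0$ on $\Omega^+$ and $g>0$ on $\Omega^-$. \hfill$\square$

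\medskip\noindent
\emph{Proof of Theorem~\ref{t:ex}.}
It suffices to treat $n=2$. For $n>2$, multiply both densities by the same bump function of the remaining variables.

Let $K\subset[0,1]$ be a Cantor set of positive measure containing $0$ and $1$. Write its gaps as $]c_j-2l_j,c_j+2l_j[$, and put $I_j=[c_j-l_j,c_j+l_j]$. For small $\e_j>0$ and $|z-c_j|\le2l_j$, define
$$
\phi_j(z)=-\e_j\big((z-c_j)^2-l_j^2\big)^2,\qquad q_j=\frac{\phi_j'}{\sqrt{1-(\phi_j')^2}},\qquad\kappa_j=q_j'.
$$
Then $\phi_j=q_j=0$ at the ends of $I_j$, and $\kappa_j<0$ where $|z-c_j|\ge l_j$. For $0\le s\le6$, the map $\Psi_j(z,s)=(z+sq_j(z),s)$ is a diffeomorphism close to the identity. It has Jacobian $1+s\kappa_j$, and it preserves $S_j=I_j\times[0,6]$. Define $\eta_j$ on its image by
$$
1-\eta_j(\Psi_j(z,s))=\frac{1+5\kappa_j(z)}{1+2\kappa_j(z)}.
$$

Let $\psi_j$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $I_j$ and supported within $3l_j/2$ of $c_j$. If the $\e_j$ are small enough, then $\eta=\sum_j\psi_j(x_1)\eta_j$ is smooth on $\R\times[0,6]$ and $|\eta|<1/4$. Moreover, $\eta\ge0$ outside the sets $S_j$.

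Let $\beta\in C_c^\infty(\R)$ be even, positive on $]-1,1[$, zero elsewhere, and of integral one. Let $\chi\in C_c^\infty(\R)$ be nonnegative and equal to $1$ on $[0,1]$. With $\bar x=(x_1,-x_2)$, set
$$
f_1(x)=\chi(x_1)\beta(x_2-5),\qquad g_1(x)=\chi(x_1)(1-\eta(x))\beta(x_2-2),
$$
$$
f(x)=f_1(x)+g_1(\bar x),\qquad g(x)=g_1(x)+f_1(\bar x).
$$
These densities are smooth, have equal mass, and have disjoint supports.

We now construct the potential. On $\R\times[0,6]$, let $u=x_2$ outside the $S_j$, and let
$$
u(\Psi_j(z,s))=\phi_j(z)+s\sqrt{1+q_j(z)^2}\qquad(z\in I_j).
$$
Then $|\nabla u|=1$ in $S_j$ and $u=x_2$ on its vertical sides, so $u$ is $1$-Lipschitz. Since $\phi_j\le0$, we have $u\le x_2$, strictly if $x_1$ is interior to some $I_j$. Also $u>0$ for $x_2\ge1$. It follows that the rule $u(\bar x)=-u(x)$ gives a $1$-Lipschitz function on $\{1\le|x_2|\le6\}$. We extend it from this set to a $1$-Lipschitz function on $\R^2$.

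On a vertical line that misses all the $S_j$, the function $f-g$ is odd. Its integral from any height to $+\infty$ is nonnegative, because $\eta\ge0$. So the monotone rearrangement of $f$ onto $g$ along this line moves mass downwards. On a segment $\Psi_j(z,\cdot)$ with $z\in I_j$, both $f_1$ and $g_1$ have mass $1+5\kappa_j$ with respect to $(1+s\kappa_j)\,ds$. We use the monotone rearrangement on each such segment and, separately, on its mirror image.

The resulting map $T$ pushes $f$ to $g$ and satisfies $u(x)-u(T(x))=|x-T(x)|$. So $T$ is optimal and $u$ is a potential. For $z$ interior to $I_j$, a segment and its mirror image lie on different rays, since $u<x_2$ on the former. Hence $T$ is the monotone optimal map.

Finally, consider the point $(c_j+l_j,5+\tau)$, where $0\le\tau\le1/2$. Put $\kappa=\kappa_j(c_j+l_j)<0$ and
$$
V(\tau)=\int_\tau^1\beta(t)\,dt,\qquad V_1(\tau)=\int_\tau^1t\beta(t)\,dt.
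$$
At this point, $T$ has a limit from the left at height $2+\tau'$ and a limit from the right at height $2+\tau''$, where
$$
V(\tau)+\frac{\kappa V_1(\tau)}{1+5\kappa}=V(\tau')+\frac{\kappa V_1(\tau')}{1+2\kappa},\qquad V(\tau)=\frac{1+5\kappa}{1+2\kappa}\,V(\tau'').
$$
Uniformly in $\tau$, these equations give $|\tau'-\tau|\le C\kappa^2$ and $|\tau''-\tau|\ge c|\kappa|$. So, if the $\e_j$ are small, $T$ jumps at every point of $\{c_j+l_j\}\times[5,11/2]$, for every $j$.

The points $c_j+l_j$ accumulate at every point of $K$. Therefore an open set on which $T$ has a continuous representative cannot meet $K\times[5,11/2]$, which is a subset of $\Omega^+$ of positive measure. \hfill$\square$

\end{document}
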